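\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ms}{M_{\mathrm s}}
\newcommand{\Md}{M_{\mathrm d}}
\newcommand{\Astr}[1]{A_{#1}^{\mathrm{str}}}
\newcommand{\achar}[2]{[#1]_{\Astr{#2}}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}

\begin{document}
\title[The sharp $A_2$ bound in the plane]
{The sharp $A_2$ bound for the strong maximal operator in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the norm of the strong maximal operator on $L^2(\R^2,w)$ is
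at most a constant multiple of $\achar{w}{2}\sqrt{\log(e\achar{w}{2})}$.
This matches a recent lower bound of Lerner. We obtain the optimal bound
for all $1<p\le2$, and the optimal power of the rectangular $A_p$
characteristic, in both the strong and the weak type estimates, for all
$1<p<\infty$. The proof combines a martingale covering of the level sets
with a counting argument on the lattice of dyadic generations.
\end{abstract}

\maketitle

\section{Introduction}
For a function $g$ and a set $R$, write $g_R:=|R|^{-1}\int_Rg$ and
$g(R):=\int_Rg$. By a theorem of Buckley~\cite{B93}, the norm of the
Hardy--Littlewood maximal operator on $L^p(w)$ is
$O([w]_{A_p}^{1/(p-1)})$, and this order is attained. We study the
corresponding problem for
\[
 \Ms f(x):=\sup_{R\ni x}|f|_R,\qquad
 \achar{w}{p}:=\sup_R\,w_R\,\sigma_R^{\,p-1},\qquad
 \sigma:=w^{-1/(p-1)},
\]
where $R$ runs over the axis-parallel rectangles in $\R^n$. Throughout,
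\[
 K:=\achar{w}{p}^{1/(p-1)},\qquad L:=\log(eK).
\]

Let $\alpha_p(n)$ be the infimum of those $\alpha$ for which
$\norm{\Ms}_{L^p(w)\to L^p(w)}\lesssim\achar{w}{p}^\alpha$ uniformly
in $w$. Using Buckley's theorem once in each variable, one finds that
\begin{equation}\label{eq:iteration}
 \norm{\Ms}_{L^p(w)\to L^p(w)}\lesssim K^n,
\end{equation}
and Luque, P\'erez and Rela~\cite{LPR17} asked whether $K^n$ may be
replaced by $K$. Lerner~\cite{L26} recently gave a negative answer: for
$n=p=2$ the norm can be as large as $cK\sqrt{\log K}$. Shortly afterwards,
Ombrosi and Rey~\cite{OR26} improved~\eqref{eq:iteration} by showing that
\[
 \alpha_p(n)\le\frac n{p-1}-\frac{\lfloor n/2\rfloor}{2p(p-1)}.
\]
For $n=p=2$, these results place the optimal bound between
$K\sqrt{\log K}$ and $K^{7/4}$. We close this gap by showing that Lerner's
example is extremal.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$ and $w\in\Astr{p}(\R^2)$. Then
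\[
 \norm{\Ms}_{L^p(w)\to L^p(w)}\le C_p\,KL^{\max(1/p,\,1/p')}.
\]
There are weights with arbitrarily large $K$ for which this norm is at
least $c_pKL^{1/p}$. Thus $\alpha_p(2)=1/(p-1)$ for every $p$, and the
estimate is optimal for $1<p\le2$. In particular, the sharp $A_2$ bound is
\[
 \norm{\Ms}_{L^2(w)\to L^2(w)}
 \le C\achar{w}{2}\sqrt{\log(e\achar{w}{2})}.
\]
\end{theorem}

The same method determines the weak type exponent. For $p=2$ it equals
$3/4$; the upper bound in~\cite{OR26} is $5/4$.

\begin{theorem}\label{thm:weak}
Let $1<p<\infty$ and $w\in\Astr{p}(\R^2)$. Then
\[
 \norm{\Ms}_{L^p(w)\to L^{p,\infty}(w)}\le C_p\,(KL)^{1-\frac1{2p}}.
\]
There are weights with arbitrarily large $K$ for which this norm is at
least $c_pK^{1-\frac1{2p}}$.
\end{theorem}

Grouping the variables in pairs, as in~\cite{OR26}, and applying
Theorem~\ref{thm:main} on two-dimensional slices, we also obtain
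\[
 \alpha_p(n)\le\frac{\lceil n/2\rceil}{p-1},\qquad n\ge2.
\]
We do not determine $\alpha_p(n)$ for $n\ge3$. The exact power of the
logarithm also remains open in Theorem~\ref{thm:weak}, and in
Theorem~\ref{thm:main} when $p>2$.

The proof has three steps. We first cover the level sets of the maximal
function by rectangles whose total area is controlled by a martingale
energy. The rectangles are examined in the order of one of their sides, as
in the work of C\'ordoba and Fefferman~\cite{CF75}, but the covering is
exact, so that no Tauberian constant of $w$ enters. We then bound the
energy of all levels at once. The model for this step is a family of
dyadic rectangles through one point which is closed under intersections:
if each member contains at most $K$ members, then there are $O(KL)$
members in all. The hyperbolic family of~\cite{L26} is of this kind, and
intersections of rectangles from a single level are also the main tool
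in~\cite{OR26}. Our rectangles are sorted according to a local entropy, a
device familiar from the entropy bumps of Treil and Volberg~\cite{TV16}.
In the last step we sum over the dyadic values of the function.

\section{Proof of Theorem~\ref{thm:main}}
Implicit constants depend at most on $p$.

\subsection{The dyadic model and two one-dimensional lemmas}
By the one-third trick in each variable (see, e.g.,~\cite{LPW15}), it
suffices to treat the maximal operator $\Md$ of a product of two dyadic
grids. The definition of $K$ and Jensen's inequality give
\begin{align}
 w_R&\le(K/\sigma_R)^{p-1},\label{eq:Ap}\\
 \sigma_R&\le K\exp\big((\log\sigma)_R\big).\label{eq:Ainfty}
\end{align}
By~\eqref{eq:Ainfty}, $\sigma_R\le K((\sigma^\delta)_R)^{1/\delta}$ for
every $\delta>0$.

Until Section~\ref{sec:sum} we work in the following \emph{finite model}.
We fix a dyadic square, identified with $\Omega=[0,1)^2$, and an integer
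$N$. Intervals are dyadic subintervals of $[0,1)$ of length at least
$2^{-N}$, and rectangles are products of such intervals. All functions are
strictly positive and constant on the dyadic squares of side $2^{-N}$.
About $w$ and $\sigma$ we assume only~\eqref{eq:Ap}
and~\eqref{eq:Ainfty}; both are preserved when the original weights are
averaged over these squares. By Jensen's inequality, the average of
$\sigma$ over a fixed interval in one variable satisfies the
one-dimensional form of~\eqref{eq:Ainfty} in the other variable.

The first lemma is essentially known; compare~\cite{HP13,HPR12}. In it,
$\Delta_Iu$ is half the difference of the averages of $u$ over the halves
of $I$, and a star denotes the dyadic maximal function relative to the
interval of integration.

\begin{lemma}\label{lem:one}
Let $\sigma$ satisfy~\eqref{eq:Ainfty} on $[0,1)$, let $u\le\sigma$, and
put $\varepsilon=1/(16K)$.
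\begin{enumerate}
\item[(a)] For every $I$, we have $\int_I\sigma^*\le4K\sigma(I)$ and
$\int_I(\sigma^*/\sigma_I)^\varepsilon\sigma\le2\sigma(I)$.
\item[(b)] For every integer $m\ge1$,
\[
 \sum_I|I|\frac{(\Delta_Iu)^2}{u_I+2^{-m}\sigma_I}\lesssim mK\norm{u}_1.
\]
\item[(c)] If $w$ satisfies~\eqref{eq:Ap}, then
$\int_0^1(u^*)^pw\lesssim K^p\norm{u}_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first bound follows from $\sigma^*\le K((\sigma^{1/2})^*)^2$ and
Doob's inequality. Normalize $|I|=\sigma_I=1$. Applying this bound on the
maximal intervals of $\{\sigma^*>t\}$, $t\ge1$, we get
\[
 \int_{\{\sigma^*>t\}}\sigma^*\le4K\sigma(\{\sigma^*>t\})
 \le8Kt\,|\{\sigma^*>t\}|.
\]
Integrate against $\varepsilon t^{\varepsilon-1}dt$. For
$Y=\int_I(\sigma^*)^{1+\varepsilon}$ this yields
$Y\le4K+8K\varepsilon Y$, so that $Y\le8K$, and then
$\int_I(\sigma^*)^\varepsilon\sigma\le1+2\varepsilon Y\le2$.

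(b) Suppose that $u_I\ge2^{-i}\sigma_I$, where $i\ge1$. We have
$(1+x)\log(1+x)+(1-x)\log(1-x)\ge x^2$ for $|x|<1$. Telescoping, and then
using Jensen's inequality for $u\,dx/u(I)$ together with (a), we obtain
\[
 \sum_{I'\subset I}|I'|\frac{(\Delta_{I'}u)^2}{u_{I'}}
 \le2\int_Iu\log\frac u{u_I}
 \le2u(I)\Big(i+\frac1\varepsilon\log\frac{2\sigma(I)}{u(I)}\Big)
 \lesssim iK\,u(I).
\]
Now sum over the maximal such $I$ and use the numerical inequality
\begin{equation}\label{eq:numerical}
 \frac1{x+2^{-m}y}\le\frac2x\sum_{i\ge m}2^{m-i}\ind_{\{x\ge2^{-i}y\}},
 \qquad x,y>0.
\end{equation}

(c) Let $\mathcal P$ be the family of principal intervals obtained by
stopping each time the average of $u$ more than doubles. Its members have
disjoint subsets of at least half their length, so (a) gives
$\sum_{I\in\mathcal P,\,I\subset I_0}\sigma(I)\le8K\sigma(I_0)$.
By~\eqref{eq:Ap} and the Carleson embedding theorem,
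\[
 \int(u^*)^pw\lesssim K^{p-1}\sum_{I\in\mathcal P}
 \Big(\frac{u_I}{\sigma_I}\Big)^p\sigma(I)
 \lesssim K^p\int\Big(\frac u\sigma\Big)^p\sigma\le K^p\norm{u}_1.
 \qedhere
\]
\end{proof}

Given a sequence $(\phi_r)$, call a set of indices \emph{separated} if
$\max_{[r,r']}\phi-\min_{[r,r']}\phi\ge1$ for any two of its elements
$r<r'$. Every subset of a separated set is separated.

\begin{lemma}\label{lem:ville}
Let $v_0=v_I,v_1,v_2,\dots$ be the dyadic martingale of a positive
function $v$ on $I$. Put $\phi_r=\log v_r$, and equip $I$ with the
probability measure $v\,dx/v(I)$. Let $T\ge0$.
\begin{enumerate}
\item[(a)] If $(Z_r)$ is a positive supermartingale for Lebesgue measure,
then, with probability at least $1-e^{-T}$,
\[
 \log(Z_r/Z_0)\le\phi_r-\phi_0+T\quad\text{for all }r.
\]
\item[(b)] The probability that $\{r:\phi_r\le\phi_0+T\}$ contains a
separated set of $n$ elements is at most $Ce^{T/2-cn}$, where $C,c>0$ are
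absolute.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Ville's maximal inequality for $Z_r/v_r$, which is a
supermartingale for $v\,dx$.

For (b), let $\rho_0=0$ and let $\rho_{i+1}$ be the first $r>\rho_i$ with
$|\phi_r-\phi_{\rho_i}|\ge1/2$, or $\infty$ if there is none. Put
$\kappa=1/\cosh(1/4)<1$. We have $\sqrt y\le\kappa(1+y)/2$ whenever
$|\log y|\ge1/2$. Optional stopping and induction therefore give
\[
 \frac1{|I|}\int_{\{\rho_i<\infty\}}(v_{\rho_i}/v_0)^{1/2}\,dx\le\kappa^i.
\]
Hence the event $E_i=\{\rho_i<\infty,\ \phi_{\rho_i}\le\phi_0+T+1/2\}$ has
probability at most $e^{T/2+1/4}\kappa^i$. If $r<r'$ belong to a separated
set, then $(r,r']$ contains some $\rho_i$. So, on the event in (b), the
last $\rho_i$ not exceeding the largest element of the set has $i\ge n-1$,
and $E_i$ occurs. It remains to sum over $i\ge n-1$.
\end{proof}

We return to the square. A rectangle $R=I\times J$ has \emph{generation}
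$(r,s)$ if $|I|=2^{-r}$ and $|J|=2^{-s}$. If $J^\pm$ are the halves of
$J$, put
\[
 \Delta_Rh:=\tfrac12(h_{I\times J^+}-h_{I\times J^-}),
\]
with $\Delta_Rh=0$ when $s=N$. We write $h_{r,s}$ and $\Delta_{r,s}h$ for
the functions of $z\in\Omega$ equal to $h_R$ and $\Delta_Rh$ on each $R$
of generation $(r,s)$. Thus $h_{r,s+1}=h_{r,s}\pm\Delta_{r,s}h$. Note that
an average at most doubles when one index increases by one. Finally, set
$M_1h:=\max_rh_{r,N}$.

\subsection{The covering lemma}
Call a family of rectangles $I\times J$ \emph{layered} if its members with
the same $J$ are pairwise disjoint.

\begin{lemma}\label{lem:cover}
Let $u,v$ be functions with $u\le\sigma$, let $t>0$, and let $U$ be the
union of the rectangles satisfying
\begin{equation}\label{eq:level}
 t<u_R\le2t,\qquad t/2<v_R<4t.
\end{equation}
There is a layered family $\cA$, with $t/4\le u_R,v_R\le5t$ for all
$R\in\cA$, such that
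\[
 t^pw\big(U\setminus\{M_1u>t/2\}\big)\lesssim
 K^{p-1}\sum_{m\ge1}2^{-m(p-1)/2}\sum_{R\in\cA^m}|R|\,
 \frac{(\Delta_Ru)^2+(\Delta_Rv)^2}t,
\]
where $\cA^m:=\{R\in\cA:2^{m-1}\le4\sigma_R/t<2^m\}$.
\end{lemma}

\begin{proof}
Say that $R$ has type $m$ if $2^{m-1}\le4\sigma_R/t<2^m$. Put
$\delta_m=\delta2^{-m(p-1)/4}$, with $\delta$ chosen so that
$\sum_{m\ge1}\delta_m=1/4$. Going down the tree of intervals $J$, we
construct families $\cI_J$ of disjoint intervals. Each member carries
counters $X_h^m$, where $h\in\{u,v\}$ and $m\ge1$. If $\widehat J$ is the
parent of $J$, we obtain $\cI_J$ from $\cI_{\widehat J}$ in two moves. For
$J=[0,1)$ we start from the empty family and make only the second move.
\begin{enumerate}
\item For $I\in\cI_{\widehat J}$, let $m$ be the type of
$I\times\widehat J$, and add $h_{I\times J}-h_{I\times\widehat J}$ to
$X_h^m$ for $h=u,v$. If now $|X_h^m|>\delta_mt$, remove $I$ and say that
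$I\times J$ is \emph{stopped} by $(h,m)$.
\item Insert, with zero counters, every $I$ which is not present and for
which $I\times J$ satisfies~\eqref{eq:level}. Then keep only the maximal
intervals.
\end{enumerate}
Let $\cA=\{I\times J:I\in\cI_J\}$. While an interval stays in the family,
its two averages differ by at most $t/4$ from their values at insertion.
Hence $3t/4<u_R\le5t$ and $t/4\le v_R\le5t$ on $\cA$. In particular, every
$R\in\cA$ has a type $m\ge1$.

Let $(x,y)\in U$ and follow the intervals $J\ni y$. At some stage $x$ is
covered by $\cI_J$, and it can cease to be covered only through the first
move. Thus either $(x,y)$ lies in a stopped rectangle, or $x$ is still
covered when $|J|=2^{-N}$, in which case $M_1u(x,y)>t/2$.

During one stay of $I$ in the family, $X^m_h$ is a martingale in $y$, and
the end of the stay is a stopping time. By Chebyshev's inequality and the
orthogonality of martingale differences,
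\[
 \sum_{R\text{ stopped by }(h,m)}|R|
 \le(\delta_mt)^{-2}\sum_{R\in\cA^m}|R|(\Delta_Rh)^2.
\]
A rectangle $R$ stopped by $(h,m)$ is half of a rectangle of type $m$, so
$w(R)\lesssim K^{p-1}(2^mt)^{1-p}|R|$ by~\eqref{eq:Ap}. Summation over $h$
and $m$ completes the proof.
\end{proof}

\subsection{The local estimate}
In this and the next two subsections we use only~\eqref{eq:Ainfty}, which
is unchanged when $\sigma$ is multiplied by a constant. Fix functions
$v,h$ with $v\le\sigma$ and $v\le h$, and set $d\mu=v\,dz$,
$g=\sigma^{1/4}$,
\[
 \phi_{r,s}:=\log v_{r,s},\qquad
 B_{r,s}:=\phi_{r,N}-\phi_{r,s},\qquad
 F_{r,s}:=\frac{v_{r,s}}{\sigma_{r,s}},\qquad
 \gamma_{r,s}:=\frac{\Delta_{r,s}g}{g_{r,s}}.
\]
Then $F_{r,s}\le1$ and
\begin{equation}\label{eq:g}
 (g_{r,s})^4\le\sigma_{r,s}\le K(g_{r,s})^4.
\end{equation}
A set of indices is \emph{$s$-separated} at $z$ if it is separated for the
sequence $r\mapsto\phi_{r,s}(z)$. For $\eta>0$ define, pointwise in $z$,
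\[
 H^\eta_{r,s}:=\sum_{\tau\ge s}\ \max_P\sum_{\rho\in P}\gamma_{\rho,\tau}^2,
\]
where $P$ runs over the $\tau$-separated subsets of
$\{\rho\ge r:F_{\rho,\tau}\le\eta\}$.

\begin{lemma}\label{lem:local}
If $R$ has generation $(r,s)$, then
$\int_RH^\eta_{r,s}\,d\mu\lesssim\eta K\sigma(R)$.
\end{lemma}

\begin{proof}
Fix $\tau\ge s$ and $k\in\mathbb Z$, and let
\[
 \Lambda_k=\{\rho\ge r:F_{\rho,\tau}\le\eta,\ k\le\phi_{\rho,\tau}<k+1\}.
\]
Given $\alpha>0$, consider the maximal rectangles $R'\subset R$ of a
generation $(\rho,\tau)$ with $\rho\in\Lambda_k$ and
$\gamma^2_{\rho,\tau}>\alpha$. By Lemma~\ref{lem:ville}(b) with $T=1$,
\[
 \int_{R'}\max_P\#\{\rho\in P\cap\Lambda_k:\gamma^2_{\rho,\tau}>\alpha\}
 \,d\mu\lesssim\mu(R')\lesssim e^k|R'|.
\]
Summing over $R'$ and integrating in $\alpha$, we obtain
\begin{equation}\label{eq:one-level}
 \int_R\max_P\sum_{\rho\in P\cap\Lambda_k}\gamma^2_{\rho,\tau}\,d\mu
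 \lesssim e^k\int_R\max_{\rho\in\Lambda_k}\gamma^2_{\rho,\tau}\,dz.
\end{equation}
If $\rho\in\Lambda_k$, then $e^k\le\eta K(g_{\rho,\tau})^4$
by~\eqref{eq:g}. Therefore
$e^k\gamma_{\rho,\tau}^2\le(e^k\eta K)^{1/2}(\Delta_{\rho,\tau}g)^2$, and
$\Lambda_k$ is empty unless $e^k\le\eta KG^4$, where
$G=\max_{r'\ge r,\,s'\ge s}g_{r',s'}$. Summing~\eqref{eq:one-level} over
$k$ and $\tau$ gives
\[
 \int_RH^\eta_{r,s}\,d\mu\lesssim\eta K\int_RG^2S^2\,dz,\qquad
 S:=\Big(\sum_{\tau\ge s}\max_{\rho\ge r}(\Delta_{\rho,\tau}g)^2\Big)^{1/2}.
\]
Both $G$ and $S$ have $L^4(R)$ norm $\lesssim\norm{g}_{L^4(R)}$. For $G$
this is Doob's inequality in each variable. For $S$ it follows from the
$L^4(\ell^2)$ maximal inequality of Fefferman and Stein~\cite{FS71} in $x$
and the $L^4$ bound for the dyadic square function in $y$. Since
$\int_Rg^4=\sigma(R)$, the lemma follows from the Cauchy--Schwarz
inequality.
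\end{proof}

\subsection{Regular generations and the counting lemma}
Let $m\ge1$ be an integer and put $\ell=C_1mL$, where $C_1$ is a large
absolute constant. Given $z$ and $(r,s)$ with $F_{r,s}\ge2^{-m}$, let
$\tau_j$, $0\le j\le m+1$, be the first $\tau\ge s$ with
$F_{r,\tau}\ge2^{j-m}$, or $N$ if there is none. Thus
$s=\tau_0\le\dots\le\tau_{m+1}=N$. We call $(r,s)$ \emph{$m$-regular} at
$z$ if $F_{r,s}\ge2^{-m}$ and the following conditions hold at $z$.
\begin{enumerate}
\item[(R1)] $\sum_{\tau\ge s}(\Delta_{r,\tau}h/h_{r,\tau})^2\le4B_{r,s}+\ell$.
\item[(R2)] For $s\le s'\le s''\le N$,
\[
 -\ell\le\phi_{r,s''}-\phi_{r,s'}
 \le\min\Big(C_1mK,\ \ell+32\sum_{s'\le\tau<s''}\gamma_{r,\tau}^2\Big).
\]
\item[(R3)] Every $N$-separated subset of $[r,N]$ has at most $C_1mK$
elements.
\item[(R4)] Whenever $\tau_j<N$, we have
$H^{2^{j+1-m}}_{r,\tau_j}\le C_1mK$, and
$B_{\rho,\tau_j}\ge B_{r,\tau_j}-\ell$ for all $\rho\ge r$.
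\end{enumerate}

\begin{lemma}\label{lem:regular}
Let $R$ have generation $(r,s)$ and satisfy
$\max(\sigma_R,h_R)\le2^mv_R$. If $C_1$ is large enough, then $(r,s)$ is
$m$-regular on $R$ outside a set of $\mu$-measure at most $\mu(R)/10$.
\end{lemma}

\begin{proof}
Probabilities refer to $\mu/\mu(R)$ on $R$. We discard a bounded number of
events, each of which has arbitrarily small probability if the absolute
constants in the $O$-terms are large. Note that $\log(mK)\le mL\le mK$.

For (R1), we use $\frac12(\sqrt{1+x}+\sqrt{1-x})\le e^{-x^2/8}$. It shows
that
\[
 Z_{s'}=(h_{r,s'})^{1/2}\exp\Big(\frac18\sum_{s\le\tau<s'}
 (\Delta_{r,\tau}h/h_{r,\tau})^2\Big)
\]
is a Lebesgue supermartingale in $y$. Since
$\log(h_{r,N}/h_{r,s})\ge B_{r,s}-m$, Lemma~\ref{lem:ville}(a) gives (R1).

Next, Lemma~\ref{lem:ville}(a) with $Z_\tau=\sigma_{r,\tau}$ allows us to
assume that
\begin{equation}\label{eq:F-lower}
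 -O(m)\le\log F_{r,\tau}\le0\qquad(\tau\ge s).
\end{equation}
Since $v\le\sigma$ and $\sigma(R)\le2^m\mu(R)$, Lemma~\ref{lem:one}(a) and
Chebyshev's inequality allow us to assume also that
\begin{equation}\label{eq:phi-upper}
 \phi_{r,\tau}-\phi_{r,s}\le m+\log(\sigma_{r,\tau}/\sigma_{r,s})
 \le O(mK)\qquad(\tau\ge s).
\end{equation}
Apply the same argument in $x$, on the rectangles of generation $(r,N)$ on
which~\eqref{eq:F-lower} holds. It gives
$\phi_{\rho,N}-\phi_{r,N}\le O(mK)$ for $\rho\ge r$, and then
Lemma~\ref{lem:ville}(b) gives (R3).

For (R2), let $s_l$, $l=0,1,\dots$, be the first $\tau\ge s$ with
$\phi_{r,\tau}\ge\phi_{r,s}+l$, or $\infty$ if there is none.
By~\eqref{eq:phi-upper}, only $O(mK)$ values of $l$ matter. On the
rectangles of generation $(r,s_l)$ apply Lemma~\ref{lem:ville}(a), with
$T=O(mL)$, to $Z=1$ and to
\[
 Z_{s''}=(g_{r,s''})^8\exp\Big(-32\sum_{s_l\le\tau<s''}\gamma_{r,\tau}^2\Big).
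\]
The latter is a supermartingale because
$\frac12((1+x)^8+(1-x)^8)\le e^{32x^2}$ for $|x|\le1$. By~\eqref{eq:g}
and~\eqref{eq:F-lower}, $8\log g_{r,\tau}=2\phi_{r,\tau}+O(mL)$. After a
union bound over $l$, we therefore have
\begin{equation}\label{eq:from-sl}
 -O(mL)\le\phi_{r,s''}-\phi_{r,s_l}
 \le32\sum_{s_l\le\tau<s''}\gamma_{r,\tau}^2+O(mL)\qquad(s''\ge s_l).
\end{equation}
Given $s'\le s''$, choose $l$ with $s_l\le s'<s_{l+1}$. The left
inequality in~\eqref{eq:from-sl} shows that
$\phi_{r,s'}=\phi_{r,s}+l+O(mL)$ and gives the lower bound in (R2).
With~\eqref{eq:phi-upper} it also gives the bound $C_1mK$. If
$s''<s_{l+1}$, then $\phi_{r,s''}-\phi_{r,s'}\le O(mL)$. Otherwise we
use~\eqref{eq:from-sl} for $l+1$, together with
$\phi_{r,s_{l+1}}\le\phi_{r,s}+l+2$. This proves (R2).

For (R4), fix $j\le m$. The rectangles $R'$ of generation $(r,\tau_j)$
with $\tau_j<N$ are disjoint and satisfy $2^{j-m}\sigma(R')\le\mu(R')$. By
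Lemma~\ref{lem:local} and Chebyshev's inequality, the first assertion
fails with probability $O(1/(C_1m))$. On each rectangle of generation
$(r,N)$ in $R'$, apply Lemma~\ref{lem:ville}(a) in $x$ with
$Z_\rho=v_{\rho,\tau_j}$. Outside probability $e^{-\ell}$ we get
\[
 \phi_{\rho,\tau_j}-\phi_{r,\tau_j}\le\phi_{\rho,N}-\phi_{r,N}+\ell
 \qquad(\rho\ge r),
\]
which is the second assertion. A union bound over $j$ ends the proof.
\end{proof}

The next lemma concerns a single point $z$.

\begin{lemma}\label{lem:count}
Let $(r_i,s_i)$ be $m$-regular at $z$, with distinct $r_i$. Suppose that,
for every $s\le N$, the set $\{r_i:s_i\le s\}$ is $s$-separated at $z$.
Then, at $z$,
\[
 \sum_i\sum_{s\ge s_i}\Big(\frac{\Delta_{r_i,s}h}{h_{r_i,s}}\Big)^2
 \lesssim m^4KL.
\]
\end{lemma}

\begin{proof}
By (R3) for the smallest $r_i$, there are at most $C_1mK$ indices $i$. In
view of (R1), it is enough to show that
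$\sum_iB_{r_i,s_i}\lesssim m^4KL$.

The times $\tau_j$ associated with $(r_i,s_i)$ split $B_{r_i,s_i}$ into
$m+1$ increments. Let
\[
 d_i=\phi_{r_i,e_i}-\phi_{r_i,a_i},\qquad
 a_i=\tau_{j_i},\quad e_i=\tau_{j_i+1},
\]
be the largest one. The indices with $d_i<8\ell$ contribute $O(m^3KL)$,
and we discard them. For each remaining $i$ we have $d\le d_i<2d$ for some
$d\in\{8\ell,16\ell,32\ell,\dots\}$, and
\[
 B_{r_i,s_i}\le2(m+1)d,\qquad -\ell\le B_{r_i,a_i}\le2(m+1)d.
\]
By (R2), $d$ takes $O(L)$ values. Sort the indices according to $j_i$, $d$
and $\lfloor4B_{r_i,a_i}/d\rfloor$. There are $O(m^2L)$ classes, so it
suffices to prove that each class has $O(mK/d)$ elements.

Fix a class, with parameters $j$ and $d$, and label by $0$ its member with
the smallest $r_i$. Since $d_0>0$, we have $a_0<N$. For $i$ in the class
put $a_i'=\max(a_i,a_0)$. Then
\[
 B_{r_i,a_i'}\ge B_{r_i,a_i}-d/4-\ell.
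\]
Indeed, this is trivial if $a_i'=a_i$, and otherwise it follows from (R4)
for $(r_0,s_0)$ and from $B_{r_0,a_0}\ge B_{r_i,a_i}-d/4$. Subtracting
$B_{r_i,e_i}=B_{r_i,a_i}-d_i$, we find that
\[
 \phi_{r_i,e_i}-\phi_{r_i,a_i'}\ge3d/4-\ell\ge d/2+\ell.
\]
The lower bound in (R2) now forces $a_i'<e_i$, and the upper bound gives
\[
 \sum_{a_i'\le\tau<e_i}\gamma_{r_i,\tau}^2\ge d/64.
\]
Every $\tau$ in this sum satisfies $\tau\ge a_0$, $\tau\ge s_i$ and
$F_{r_i,\tau}<2^{j+1-m}$. Thus, for fixed $\tau$, the $r_i$ which occur
form one of the sets $P$ in the definition of $H^{2^{j+1-m}}_{r_0,a_0}$.
Summing over the class and using (R4), we see that the class has at most
$64C_1mK/d$ elements.
\end{proof}

\subsection{The energy estimate}
Put
\[
 \cE_m(h):=\sum_s\int_\Omega
 \frac{(\Delta_{N,s}h)^2}{h_{N,s}+2^{-m}\sigma_{N,s}}\,dz.
\]
This quantity involves averages in $y$ only, so it can be estimated by
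Lemma~\ref{lem:one}(b).

\begin{lemma}\label{lem:energy}
Let $v\le\sigma$, $v\le h$ and $m\ge1$. For $k\in\mathbb Z$, let $\cA_k$
be a layered family of rectangles satisfying
\[
 2^{k-3}\le v_R\le2^{k+3},\qquad \sigma_R\le2^mv_R,\qquad h_R\le21v_R.
\]
Then
\[
 \sum_k\sum_{R\in\cA_k}|R|\frac{(\Delta_Rh)^2}{h_R}
 \lesssim\cE_m(h)+m^4KL\norm{v}_1.
\]
\end{lemma}

\begin{proof}
We may restrict $k$ to one residue class modulo $30$. The families $\cA_k$
are then disjoint; let $\cA$ be their union. Set
\[
 b_{r,s}:=\frac{\Delta_{r,s}h}{h_{r,s}+2^{-m}\sigma_{r,s}},\qquad
 d\nu:=(h+2^{-m}\sigma)\,dz\ge d\mu.
\]
For fixed $s$, the sequence $(b_{r,s})_r$ is a $\nu$-martingale, and
$\sum_s\int b_{N,s}^2\,d\nu=\cE_m(h)$. If $b_R$ denotes the value of
$b_{r,s}$ on a rectangle $R$ of generation $(r,s)$, the sum to be
estimated is comparable to $\sum_{R\in\cA}\mu(R)b_R^2$.

Let $R\in\cA$ have generation $(r,s)$, and let $z\in R$. Let $r'$ and
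$r''$ be the first indices $\rho\ge r$ at which $\phi_{\rho,s}-\phi_{r,s}$
leaves $(-5,5)$ and $(-5,11)$, respectively, with value $N$ if this never
happens. Call $[r,r'']$ the \emph{window} of $R$ at $z$. For fixed $z$ and
$s$, each $\cA_k$ supplies at most one rectangle. The corresponding
intervals $[r,r'')$ are disjoint, since the values of $\phi_{\rho,s}$ on
them lie in disjoint ranges: $16+6\log2<30\log2$. Hence each index lies in
at most two windows.

Let $O_R=\max_{r\le\rho\le r''}|b_{\rho,s}-b_{r,s}|$. Doob's inequality,
orthogonality and the disjointness just noted give
\begin{equation}\label{eq:osc}
 \sum_{R\in\cA}\int_RO_R^2\,d\mu
 \le4\sum_s\sum_{\rho<N}\int(b_{\rho+1,s}-b_{\rho,s})^2\,d\nu
 \le4\cE_m(h).
\end{equation}

Call $R$ \emph{good} at $z\in R$ if the following conditions hold.
\begin{enumerate}
\item[(G1)] For $Z=1,\sigma,h$ and all $\rho\ge r$, we have
$Z_{\rho,s}/v_{\rho,s}\le e^4Z_{r,s}/v_{r,s}$.
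\item[(G2)] For all $\tau\ge s$,
\[
 \phi_{r',\tau}-\phi_{r,\tau}\ge\phi_{r',s}-\phi_{r,s}-4,\qquad
 \phi_{r'',\tau}-\phi_{r',\tau}\ge\phi_{r'',s}-\phi_{r',s}-4.
\]
\item[(G3)] The generation $(r',s)$ is $(m+11)$-regular.
\end{enumerate}
By Lemma~\ref{lem:ville}(a) in $x$, (G1) fails on $\mu$-measure at most
$3e^{-4}\mu(R)$. For (G2), apply the same lemma in $y$: on the rectangles
of generation $(r',s)$ with $Z_\tau=v_{r,\tau}$, and on those of
generation $(r'',s)$ with $Z_\tau=v_{r',\tau}$. This removes at most
$2e^{-4}\mu(R)$. As $21e^4<2^{11}$, Lemma~\ref{lem:regular} applies, with
$m+11$ in place of $m$, to every rectangle of generation $(r',s)$
containing a point where (G1) holds. Thus $R$ is good on at least half of
its $\mu$-measure, and
\begin{equation}\label{eq:good}
 \sum_{R\in\cA}\mu(R)b_R^2
 \le2\int\sum_{R\text{ good at }z}b_R^2\,d\mu(z).
\end{equation}

Fix $z$. If $R$ is good and $r''<N$, then both exits are upward, by (G1)
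with $Z=1$. Since $\phi_{r',s}-\phi_{r,s}\le5+\log2$, the increments of
$\phi_{\cdot,s}$ over $[r,r']$ and $[r',r'']$ are both at least $5$. By
(G2),
\begin{equation}\label{eq:persist}
 \phi_{r',\tau}-\phi_{r,\tau}\ge1,\qquad
 \phi_{r'',\tau}-\phi_{r',\tau}\ge1\qquad(\tau\ge s).
\end{equation}
Go through these rectangles in order of nondecreasing $s$. Select the pair
$(r',s)$ if the window $[r,r'']$ contains the first index of no previously
selected pair. Let $(r_i,s_i)$ be the selected pairs. Given two of them,
one of the intervals $[r,r']$, $[r',r'']$ of the later pair lies between
their first indices. By~\eqref{eq:persist} and (G3), the selected pairs
therefore satisfy the assumptions of Lemma~\ref{lem:count}, with $m+11$ in
place of $m$.

The window of every good rectangle of generation $(r,s)$ contains either
$N$ or some $r_i$ with $s_i\le s$. Consequently,
\[
 \sum_{R\text{ good at }z}b_R^2
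 \le2\sum_{R\in\cA,\,R\ni z}O_R^2+4\sum_sb_{N,s}^2
 +4\sum_i\sum_{s\ge s_i}b_{r_i,s}^2.
\]
The last sum is $O(m^4KL)$ by Lemma~\ref{lem:count}. We integrate against
$\mu$ and use~\eqref{eq:osc} and~\eqref{eq:good}.
\end{proof}

\subsection{Summation over the values of the function}\label{sec:sum}
We now return to $\R^2$ and to the original weights. For integrable
$u,v\ge0$ define
\[
 \cM(u,v)(z):=\sup\{u_R:\ R\ni z\text{ dyadic},\ u_R/2<v_R<2u_R\},
\]
with $\sup\emptyset=0$. Thus $\cM(u,u)=\Md u$. It will be important that
the logarithm in the next lemma multiplies only the norm of $v$.

\begin{lemma}\label{lem:pair}
If $u\le\sigma$ and $v\le2^a\sigma$, where $a\ge0$ is an integer, then
\[
 \int\cM(u,v)^pw\lesssim K^p\big(\norm{u}_1+(1+a)^4L\norm{v}_1\big).
\]
\end{lemma}

\begin{proof}
By monotone convergence we may bound the side lengths above and below, and
then treat each largest square separately. After averaging over the
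smallest squares we are in the finite model. Strict positivity is arranged
by passing to $(1-\epsilon)u+\epsilon\sigma$ and
$(1-\epsilon)v+\epsilon\sigma$ and letting $\epsilon\to0$.

Apply Lemma~\ref{lem:cover} with $t=2^k$, $k\in\mathbb Z$, and denote the
resulting families by $\cA_k^m$. Since
$\Delta_Ru=\Delta_R(u+v)-\Delta_Rv$, we obtain
\[
 \int\cM(u,v)^pw\lesssim\int(M_1u)^pw
 +K^{p-1}\sum_{m\ge1}2^{-m(p-1)/2}\sum_{h\in\{v,u+v\}}
 \sum_k\sum_{R\in\cA_k^m}|R|\frac{(\Delta_Rh)^2}{h_R}.
\]
The first term is $O(K^p\norm{u}_1)$ by Lemma~\ref{lem:one}(c). On
$\cA_k^m$ we have $\sigma_R\le2^mv_R$ and $h_R\le21v_R$. So
Lemma~\ref{lem:energy} applies, with $2^a\sigma$ and $m+a$ in place of
$\sigma$ and $m$. By Lemma~\ref{lem:one}(b), used for $u$ with the weight
$\sigma$ and for $v$ with the weight $2^a\sigma$, the corresponding term
$\cE_{m+a}(h)$ is $\lesssim mK\norm{u}_1+(m+a)K\norm{v}_1$. It remains to
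sum over $m$.
\end{proof}

Let $f\ge0$ and write $\norm{f}$ for the norm in $L^p(\sigma)$. Since
$\norm{\sigma f}_{L^p(w)}=\norm{f}$, our goal is
\begin{equation}\label{eq:goal}
 \int\Md(\sigma f)^pw\lesssim K^p(L+L^{p-1})\norm{f}^p.
\end{equation}
Put $u_j=\sigma f\ind_{\{2^{j-1}<f\le2^j\}}$, so that
$\sum_j2^{j(p-1)}\norm{u_j}_1\approx\norm{f}^p$. By homogeneity,
Lemma~\ref{lem:pair} gives
\begin{equation}\label{eq:pair}
 \int\cM(u_j,v)^pw\lesssim
 K^p2^{j(p-1)}\big(\norm{u_j}_1+(1+a)^4L\norm{v}_1\big)
 \qquad(v\le2^{j+a}\sigma).
\end{equation}
Say that $f$ has \emph{length} $D$ if $u_j=0$ outside a set of $D$
consecutive indices. Cutting $\mathbb Z$ into intervals of $D$ integers,
we split any $f$ into disjointly supported functions of length $D$, which
we call its \emph{$D$-blocks}. Set
\[
 D_0=\lceil L^{1/(2p+1)}\rceil,\qquad D_1=\lceil C_2L\rceil,
\]
where $C_2$ depends on $p$ and is chosen below. We prove~\eqref{eq:goal}
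for length $D_0$, then for length $D_1$, and then in general. For a dyadic
rectangle $R$, write $a_j=(u_j)_R$ and $S=\sum_ja_j$; we may assume $S>0$.

\smallskip
\emph{Length $D_0$.} For some $n\in\{1,2,4,\dots\}$, at least $\sqrt n/4$
indices satisfy $S/(2n)<a_j\le S/n$. Otherwise we would have
$S\le\frac S4\sum_{i\ge0}2^{-i/2}<S$. If $j$ and $j+d$ are the extreme such
indices, then $S\le2na_j\le32(1+d)^2a_j$. Hence
\[
 \Md(\sigma f)^p\lesssim\sum_j\sum_{0\le d<D_0}(1+d)^{2p}\cM(u_j,u_{j+d})^p.
\]
By~\eqref{eq:pair} with $a=d$,
\begin{equation}\label{eq:short}
 \int\Md(\sigma f)^pw\lesssim
 K^p\Big(D_0^{2p+1}+L\sum_{d\ge0}\frac{(1+d)^{2p+4}}{2^{d(p-1)}}\Big)\norm{f}^p
 \lesssim K^pL\norm{f}^p.
\end{equation}

\smallskip
\emph{Length $D_1$.} Let $f_i$ be the $D_0$-blocks of $f$, and put
$v_j=\sum_{j'\ge j+D_0}u_{j'}$. Let $j^*$ be the largest index with
$\sum_{j\ge j^*}a_j\ge S/2$; then also $\sum_{j\le j^*}a_j\ge S/2$. If the
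indices in $(j^*-D_0,j^*]$ contribute at least $S/4$, then
$S\le8\max_i(\sigma f_i)_R$. If not, the indices $j\le j^*-D_0$ with
$a_j\ge S/(8D_1)$ contribute at least $S/8$. For each of them
$a_j\le S/2\le(v_j)_R\le S$, so there is a power of two $n_j\in[1,8D_1]$
with
\[
 a_j\le(v_j)_R/n_j<2a_j.
\]
Then $S\le4n_ja_j$, and
$S^p\le8\sum_ja_jS^{p-1}\lesssim\sum_jn_j^{p-1}a_j^p$, the sums being taken
over these indices. In both cases,
\[
 \Md(\sigma f)^p\lesssim\sum_i\Md(\sigma f_i)^p
 +\sum_{j:\,u_j\ne0}\sum_nn^{p-1}\cM(u_j,v_j/n)^p,
\]
where $n$ runs over the powers of two in $[1,8D_1]$. Observe that
$\sum_j2^{j(p-1)}\norm{v_j}_1\lesssim2^{-D_0(p-1)}\norm{f}^p$.
Thus~\eqref{eq:short} and~\eqref{eq:pair}, with $a=D_1$, give
\[
 \int\Md(\sigma f)^pw\lesssim
 K^p\big(L+D_1^{p-1}+D_1^{p+3}L\,2^{-D_0(p-1)}\big)\norm{f}^p.
\]
The last term in parentheses is bounded, and~\eqref{eq:goal} follows.

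\smallskip
\emph{The general case.} Now let $f_i$ be the $D_1$-blocks of $f$. Put
$\lambda=S/\sigma_R$ and $q=\sqrt p$. The set $\{f\le\lambda/4\}$
contributes at most $S/4$ to $S$. If the same is true of
$\{f>2^{D_1-3}\lambda\}$, then $S\le4\max_i(\sigma f_i)_R$. Otherwise
$(\sigma f^q)_R\ge(2^{D_1-3}\lambda)^{q-1}S/4$, and~\eqref{eq:Ainfty} gives
\[
 S\lesssim2^{-D_1/q'}\big((\sigma f^q)_R\big)^{1/q}(\sigma_R)^{1/q'}
 \le2^{-D_1/q'}K\,\Phi_R,\qquad
 \Phi:=\Md(\sigma f^q)^{1/q}\sigma^{1/q'}.
\]
By H\"older's inequality, $\achar{\sigma^{1-q}}{q}^{1/(q-1)}\le K$.
Using~\eqref{eq:iteration} with the exponents $p$ and $q$, we get
\[
 \norm{\Md\Phi}_{L^p(w)}
 \lesssim K^2\Big(\int\Md(\sigma f^q)^q\sigma^{1-q}\Big)^{1/p}
 \lesssim K^4\norm{f}.
\]
Choose $C_2$ so that $2^{-D_1/q'}K^5\le1$. We have shown that
\begin{equation}\label{eq:blocks}
 \Md(\sigma f)\le4\sup_i\Md(\sigma f_i)+\Psi,\qquad
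 \norm{\Psi}_{L^p(w)}\lesssim\norm{f}.
\end{equation}
Since $\sum_i\norm{f_i}^p=\norm{f}^p$, this proves~\eqref{eq:goal}, and
with it the upper bound in Theorem~\ref{thm:main}.

\subsection{The lower bound}\label{sec:lower}
We check that Lerner's example works for every $p$. The following facts
are proved in~\cite[Section~2]{L26}. Let $\theta>0$ be small and
$D=\lfloor1/(32\theta)\rfloor$. For $0\le r,s\le D$, let
$R_{r,s}=[0,2^{r-D})\times[0,2^{s-D})$, and let the cell $C_{r,s}$ be what
remains of $R_{r,s}$ after the rectangles of this form strictly contained
in it are removed. There is a weight $\sigma$, constant on the cells and
extended to $\R^2$ by reflections, with the following properties.
\begin{itemize}
\item $\sigma(C_{0,0})=1$, and $\sigma(C_{r,s})=\theta\sigma(R_{r,s})$ for
all other cells.
\item The mass $\sigma(R_{r,s})$ grows by a factor of at most $3/2$ when
one index increases by one. It is less than $2$ if $r,s\ge1$ and
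$rs\le D$.
\item For every rectangle $R\subset\R^2$ there are $r,s$ such that
$g_R\le144\,g_{R_{r,s}}$ for every $g\ge0$ which is constant on the cells
and extended in the same way.
\end{itemize}
The averages $\sigma_{R_{r,s}}$ decrease in each index, and hence
$\sigma\ge\theta\sigma_{R_{r,s}}$ on $R_{r,s}$. By the third property,
$w=\sigma^{1-p}$ has $K\lesssim\theta^{-1}$.

The function $f=\sigma\ind_{C_{0,0}}$ has norm one in $L^p(w)$. If
$r,s\ge1$ and $rs\le D$, then $|C_{r,s}|=|R_{r,s}|/4$ and
\begin{equation}\label{eq:cells}
 \Ms f\ge|R_{r,s}|^{-1}\ \text{ on }C_{r,s},\qquad
 w(C_{r,s})\gtrsim\theta^{1-p}|R_{r,s}|^p.
\end{equation}
There are $\gtrsim D\log D$ such cells. Therefore
\[
 \norm{\Ms f}_{L^p(w)}\gtrsim\theta^{-1}\Big(\log\frac1\theta\Big)^{1/p}
 \gtrsim KL^{1/p}.
\]
By~\eqref{eq:iteration}, $K\to\infty$ as $\theta\to0$.
Theorem~\ref{thm:main} is proved.\hfill$\square$

\section{Proof of Theorem~\ref{thm:weak}}
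For the lower bound, use~\eqref{eq:cells} with
$r+s=\lfloor\sqrt D\rfloor$. There are $\gtrsim\theta^{-1/2}$ such
rectangles, all of the same area. Hence
$\norm{\Ms f}_{L^{p,\infty}(w)}^p\gtrsim\theta^{1/2-p}\gtrsim K^{p-1/2}$.

For the upper bound, we first show that
\begin{equation}\label{eq:restricted}
 t^pw(\{\Md u>t\})\lesssim K^{p-1}\sqrt{KL}\,\norm{u}_1
 \qquad(0\le u\le\sigma).
\end{equation}
We may work in the finite model and assume that $t$ is an integer power of
two. By~\eqref{eq:Ap}, $t^pw(R)\lesssim K^{p-1}u(R)$ whenever $u_R>t/2$.
This settles the case $u_\Omega>2t$. It also gives
$t^pw(\{M_1u>t/2\})\lesssim K^{p-1}\norm{u}_1$, since this set is a
disjoint union of such rectangles. If $u_\Omega\le2t$, the maximal
rectangles with $u_R>t$ have $u_R\le2t$, and we apply
Lemma~\ref{lem:cover} with $v=u$. It remains to prove that
\begin{equation}\label{eq:single}
 \sum_{R\in\cA^m}e(R)\lesssim m^4\sqrt{KL}\,\norm{u}_1,\qquad
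 e(R):=\frac{|R|(\Delta_Ru)^2}{u_R+t+2^{-m}\sigma_R},
\end{equation}
because the denominator is comparable to $t$ on $\cA^m$.

Let $n=\lceil\sqrt{KL}\,\rceil$ and $3\le i\le n+2$. Split each
$R=I\times J\in\cA^m$ into pieces $I'\times J$ of two kinds: the maximal
ones with $u_{I'\times J}>2^it$, and the remaining ones with
$|I'|=2^{-N}$. By the Cauchy--Schwarz inequality, $e(R)$ is at most the sum
of $e$ over the pieces of $R$.

For each $i$, the pieces of the first kind form a layered family on which
the averages of $u$ lie in $(2^it,2^{i+1}t]$. By~\eqref{eq:numerical},
Lemma~\ref{lem:energy} with $h=v=u$, and Lemma~\ref{lem:one}(b), their
contribution, summed over all $i$, is $O(m^4KL\norm{u}_1)$.

For the pieces of the second kind we use the one-dimensional inequality
\[
 \sum_{J:\,u_J\le\lambda}|J|(\Delta_Ju)^2\le4\lambda\norm{u}_1.
\]
It follows by telescoping with the convex function equal to $x^2$ on
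$[0,2\lambda]$ and to $4\lambda(x-\lambda)$ for $x\ge2\lambda$. Applying
it in $y$ with $\lambda=t,2t,\dots,2^it$, we see that these pieces
contribute $O(n\norm{u}_1)$ for each $i$. Averaging over $i$, we bound the
sum in~\eqref{eq:single} by a constant times $(m^4KL/n+n)\norm{u}_1$. This
proves~\eqref{eq:single} and~\eqref{eq:restricted}.

Finally, let $f$ have length $D_1$. Since $L^{p,\infty}(w)$ is normable,
\eqref{eq:restricted} and H\"older's inequality give
\[
 \norm{\Md(\sigma f)}_{L^{p,\infty}(w)}
 \lesssim K^{\frac1{p'}}(KL)^{\frac1{2p}}
 \sum_j\big(2^{j(p-1)}\norm{u_j}_1\big)^{\frac1p}
 \lesssim(KL)^{\frac1{p'}+\frac1{2p}}\norm{f}.
\]
By~\eqref{eq:blocks}, the same estimate holds for every $f$. As
$\frac1{p'}+\frac1{2p}=1-\frac1{2p}$, Theorem~\ref{thm:weak}
follows.\hfill$\square$

\end{document}
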